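\documentclass[11pt, letterpaper, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\tC}{\widetilde{C}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
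\title{Recovering \'etale cyclic covers from their Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every \'etale cyclic cover of degree $n\geqslant 6$ of a curve of Clifford index at least $19$ is determined by its polarized Prym variety. The proof rests on third order differential relations for the theta functions of the Prym variety, attached to the points of the curve.
\end{abstract}
\maketitle

\section{Introduction}

This article proves a global Torelli theorem for the Prym varieties of \'etale cyclic covers. Earlier Torelli theorems in this setting concern general covers, or covers of hyperelliptic curves. Here generality is replaced by an explicit condition on the base curve, which depends neither on the cover nor on its degree (Theorem \ref{thm:main}).

\begin{thm*}
Let $f\colon\tC\to C$ and $f'\colon\tC'\to C'$ be connected \'etale cyclic covers of degree $n\geqslant 6$ of smooth complex projective curves, and assume that $\Cliff(C)\geqslant 19$. If the polarized Prym varieties of $f$ and $f'$ are isomorphic, then so are the two covers.
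\end{thm*}

Nothing is assumed about $C'$. Degrees $n\leqslant 5$ and curves of Clifford index at most $18$ are not treated, so we do not prove that the Prym map is injective on the entire moduli space.

\subsection{Cyclic Prym varieties}
A connected \'etale cyclic cover $f\colon \tC\to C$ of degree $n$ of a curve of genus $g\geqslant 2$ corresponds to a cyclic subgroup $G=\langle\eta\rangle\subset\Pic^0(C)$ of order $n$. Its Prym variety
$$P=\ker(\Nm\colon J\tC\to JC)^\circ$$
has dimension $(n-1)(g-1)$ and carries the restriction $\Xi$ of the principal polarization of $J\tC$. The assignment $f\mapsto(P,\Xi)$ is the Prym map $\mathcal P_g[n]$, defined on the moduli space $\mathcal R_g[n]$ of such covers.

\subsection{Motivation and applications}
Bor\'owka and Shatsila \cite{BS} recently proved that $\mathcal P_g[n]$ is generically injective for $g\geqslant 7$ and $n\geqslant 3$. They ask whether these maps are injective, and point out that their method cannot decide this. For $n=3$ the answer is negative by a construction of Faber \cite[\S 9]{Faber}.

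For $n\geqslant 6$ our theorem confines any failure of injectivity to curves of bounded gonality. Indeed, $\gon(C)\leqslant\Cliff(C)+3$ by \cite{CM}, so the theorem applies to all curves of gonality at least $22$. The remaining curves depend on at most $2g+37$ moduli. Thus the locus where $\mathcal P_g[n]$ fails to be injective has codimension at least $g-40$ in $\mathcal R_g[n]$.

\subsection{Previous work}
The Prym--Torelli problem has mainly been studied in three settings.
\begin{enumerate}[(i)]
\item For \'etale double covers, generic injectivity for $g\geqslant 7$ is due to Friedman--Smith \cite{FS} and Kanev \cite{Kanev}. Injectivity fails by Donagi's tetragonal construction \cite{Donagi}. The role of the Clifford index in this case is examined in \cite{LS,IL}.
\item For double covers with at least six branch points, Naranjo and Ortega \cite{NO} proved injectivity using the base locus of $|\Xi|$.
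\item For \'etale cyclic covers of higher degree, Lange and Ortega \cite{LO} proved generic finiteness in most cases. Covers of hyperelliptic curves, which have dihedral symmetry, are treated in \cite{NOPS,BNOS,Sh}.
\end{enumerate}

The closest result to ours is that of \cite{BS}. It recovers a cover from the tangent space to the image of the Prym map, and so cannot separate two branches of that image through the same point. We use the recovery of the deck group from \cite{BS}, and then work with theta functions on a single Prym variety.

Recovering curves from tangent cones to theta divisors is a classical idea, used by Andreotti--Mayer \cite{AM} for Jacobians and by Debarre \cite{Debarre} for double covers. The determinantal description of these cones is due to Kempf \cite{Kempf}, and Mumford \cite{Mumford} applied it to Prym varieties. We combine it with a cubic relation deduced from Fay's identity \cite{Fay}. The relation attached to a point of $C'$ is evaluated on theta functions coming from $C$, and this forces the point to lie on $C$.

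\subsection{Structure of the article}
Section \ref{sec:prelim} collects the tools and proves the cubic relation. In Section \ref{sec:rec} we recover first the curve and then the line bundles in $G$. The main theorem follows in Section \ref{sec:main}. Section \ref{sec:ex} gives two examples, and Section \ref{sec:low} discusses the remaining cases.

\section{Preliminaries}\label{sec:prelim}

We write $K=K_C$, denote tensor products of line bundles by juxtaposition, and put $\zeta=e^{2\pi i/n}$. The set of line bundles $\OO(q-p)$ with $p,q\in C$ is denoted by $C-C$. The locus of effective line bundles of degree $k$ is $W_k$.

\subsection{Standard facts}\label{sub:facts}
The following can be found in \cite[Chapters III--VI]{ACGH}.
\begin{enumerate}[(F1)]
\item The cohomology of a family of line bundles on a curve is locally computed by a matrix of holomorphic functions. Its derivative in a direction $v$, viewed as a map $H^0\to H^1$ from kernel to cokernel, is up to sign the cup product with the class of $v$ in $H^1(\OO)$. The matrix can be chosen to vanish at a given point, and it is then unique up to changes of bases. If the Euler characteristic is zero, its determinant defines the pullback of the theta divisor.
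\item If $D$ is effective of degree $k$ and $h^0(D)=1$, then $W_k$ is smooth at $\OO(D)$, with conormal space $H^0(K(-D))$.
\item If a base-point-free linear system defines a birational map onto its image, then the monodromy group of the points of a general member is the full symmetric group.
\end{enumerate}
We also use that $h^0(L(y))=h^0(L)$ for general $y\in C$ whenever $h^1(L)>0$.

\subsection{The deck group}
Let $\sigma$ generate the deck group of $f$. Choose the generator $\eta$ of $G$ so that $\sigma^*$ acts by $\zeta^a$ on the summand $H^0(K\eta^a)$ of $H^0(K_{\tC})$. Then
$$T_0^*P=\bigoplus_{\gamma\in G\setminus\{\OO\}}V_\gamma,\qquad V_\gamma=H^0(K\gamma).$$
The abelian subvarieties $P$ and $f^*JC$ of $J\tC$ are complementary, so the kernel of the polarization is $K(\Xi)=P\cap f^*JC$ \cite[\S 12.1]{BL}. Hence $\sigma$ is an automorphism of $(P,\Xi)$ of order $n$ that fixes $K(\Xi)$ pointwise.

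\begin{prop}[{\cite[Proposition 2.1]{BS}}]\label{prop:deck}
If $C$ is not hyperelliptic, then every automorphism of $(P,\Xi)$ fixing $K(\Xi)$ pointwise is a power of $\sigma$.
\end{prop}

\subsection{Theta functions on the Prym variety}
For $M\in\Pic^{g-1}(C)$, pull back the theta divisor of $\Pic^{n(g-1)}(\tC)$ to $P$ along $z\mapsto f^*M\otimes z$. This gives a line bundle $\mathcal L_M$ of class $\Xi$ with a section $\theta_M$, possibly zero.

\begin{lem}\label{lem:theta}
The line bundle $\mathcal L=\mathcal L_M$ is independent of $M$ and is determined by $(P,\Xi,\sigma)$. The sections $\theta_M$ with $h^0(f^*M)=0$ span $H^0(P,\mathcal L)$.
\end{lem}
\begin{proof}
Independence of $M$ holds because $P$ and $f^*JC$ are orthogonal for the Riemann form $\langle\cdot,\cdot\rangle$. Take $M$ to be a theta characteristic. The corresponding theta divisor on $J\tC$ is symmetric and $\sigma$-invariant, so its semicharacter $\chi$ is $\sigma$-invariant with values $\pm1$.

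The cover is obtained by cutting $C$ along a non-separating loop and gluing $n$ copies cyclically. Thus $H_1(\tC,\ZZ)$ is the sum of a free $\ZZ[\langle\sigma\rangle]$-module and a trivial module $\ZZ^2$. Every $\lambda\in H_1(P,\ZZ)$ therefore has the form $\mu-\sigma\mu$, and $\chi(\lambda)=(-1)^{\langle\mu,\sigma\mu\rangle}$. Moreover
$$\langle\mu,\sigma\mu\rangle=-\langle\mu,\lambda\rangle=-\langle(1-\sigma)^{-1}\lambda,\lambda\rangle,$$
with the inverse taken on $H_1(P,\mathbb Q)$. So $(P,\Xi,\sigma)$ determines the Appell--Humbert data of $\mathcal L$.

The $\theta_M$ are not all zero, since $P+f^*JC=J\tC$. Since $K(\Xi)\subset f^*JC$, their span is stable under the theta group, which acts irreducibly on $H^0(P,\mathcal L)$ \cite[\S 6.4]{BL}. Hence they span. It suffices to let $M$ range over the dense open set where $h^0(f^*M)=\sum_{\gamma\in G}h^0(M\gamma)$ vanishes.
\end{proof}

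We view sections of $\mathcal L$ as entire functions on $T_0P$, using the canonical factor of automorphy. This factor is $\sigma$-invariant. If $\theta_M(0)\neq0$, then $\theta_M\circ\sigma=\theta_M$, because both sides have the same divisor and the same value at $0$. Since $\sigma$ has no invariants in $T_0^*P$, this gives
\begin{equation}\label{eq:grad}
d\theta_M(0)=0.
\end{equation}

\subsection{Fay's identity}
Let $\vartheta$ be the Riemann theta function of $\tC$ and $E(x,y)$ its prime form. Let $N$ be a line bundle of degree $n(g-1)$ on $\tC$ with $h^0(N)=0$, and let $e$ be the corresponding argument of $\vartheta$. The Szeg\H{o} kernel
$$S(x,y)=\frac{\vartheta(e+y-x)}{\vartheta(e)E(x,y)}$$
is the unique meromorphic section of $K_{\tC}N^{-1}\boxtimes N$ whose only pole is a simple pole of residue $1$ along the diagonal. Fay's identity \cite[Corollary 2.19]{Fay} states that
\begin{equation}\label{eq:fay}
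\frac{\vartheta(e+\sum y_i-\sum x_i)}{\vartheta(e)}\cdot
\frac{\prod_{i<j}E(x_i,x_j)E(y_j,y_i)}{\prod_{i,j}E(x_i,y_j)}=\det\bigl(S(x_i,y_j)\bigr).
\end{equation}

\begin{lem}\label{lem:fay}
Let $x_1,x_2,x_3\in\tC$ be distinct points with local coordinates, and let $\partial_i\in H^0(K_{\tC})^*$ be evaluation at $x_i$. With $S_{ij}=S(x_i,x_j)$ one has
$$\partial_1\partial_2\partial_3\log\vartheta(e)=S_{12}S_{23}S_{31}+S_{13}S_{32}S_{21}.$$
\end{lem}
\begin{proof}
Multiply \eqref{eq:fay} by $\prod_jE(x_j,y_j)$, put $y_j=x_j+\varepsilon_j$, and work modulo the $\varepsilon_j^2$. The left side becomes $\vartheta(e+\sum\varepsilon_j\partial_j)/\vartheta(e)$ times units that each involve only two of the $\varepsilon_j$. The right side becomes $\det(1+T)$, where $T_{ij}=S_{ij}\varepsilon_j$ for $i\ne j$ and $T_{jj}\in\CC\varepsilon_j$. Take logarithms and compare the coefficients of $\varepsilon_1\varepsilon_2\varepsilon_3$.
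\end{proof}

\subsection{A cubic relation}
Let $x\in C$, and choose a local coordinate and a lift $\tilde x\in\tC$. For $a\in\ZZ/n$ let $u_a\in H^0(K_{\tC})^*$ evaluate the component in $H^0(K\eta^a)$ at $\tilde x$. For $a\neq0$ it is a constant vector field on $T_0P$.

\begin{prop}\label{prop:cubic}
Let $n\geqslant6$, and let $a,b,c\in\ZZ/n$ be non-zero with $a+b+c=0$. There is a symmetric function $\kappa$ on triples of non-zero elements of $\ZZ/n$, with $\kappa(a,b,c)\ne0$, such that for every $x\in C$ the operator
$$\Psi_x=\sum\kappa(a_1,a_2,a_3)\,u_{a_1}u_{a_2}u_{a_3}$$
satisfies $(\Psi_x\theta)(0)=0$ for all $\theta\in H^0(P,\mathcal L)$.
\end{prop}
\begin{proof}
Evaluation at $\sigma^i\tilde x$ is $\partial_i=\sum_m\zeta^{mi}u_m$. Put
$$F(i,j,k)=\sum\bigl(\zeta^{ai+bj+ck}-\zeta^{-ai-bj-ck}\bigr),$$
summed over the six permutations of $(a,b,c)$. Then $F$ is symmetric, odd, and invariant under simultaneous translation of $i,j,k$. Define
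$$\Psi_x=\sum_{i,j,k\text{ distinct}}\overline{F(i,j,k)}\,\partial_i\partial_j\partial_k .$$
Expanding in the $u_m$ gives the coefficients
$$\kappa(a_1,a_2,a_3)=\sum_{i,j,k\text{ distinct}}\overline{F(i,j,k)}\,\zeta^{a_1i+a_2j+a_3k}.$$
The function $\kappa$ is symmetric and odd, and it vanishes unless $a_1+a_2+a_3=0$. In particular $\kappa(0,m,-m)=0$, so $u_0$ does not occur in $\Psi_x$.

Next, $12\kappa(a,b,c)$ is the sum of $|F|^2$ over triples of distinct elements. We show that it is positive. Let $w\in\{1,2,6\}$ be the number of permutations fixing $(a,b,c)$. No two of $a,b,c$ add up to zero, so $(-a,-b,-c)$ is not a permutation of $(a,b,c)$. By orthogonality of characters, the sum of $|F|^2$ over all triples is $12wn^3$. On the other hand,
$$F(i,i,k)=2\sum_{m=a,b,c}\bigl(\zeta^{m(k-i)}-\zeta^{-m(k-i)}\bigr).$$
So the triples with a repeated entry contribute at most $24sn^2$, where $s$ is the sum of the squared multiplicities of the values other than $n/2$ among $a,b,c$. For $w=1,2,6$ we have $s\leqslant3,5,9$ respectively. If $w=1$ and $n=6$, then $\{a,b,c\}=\pm\{1,2,3\}$ and $s=2$. In all cases $wn>2s$, so $\kappa(a,b,c)\neq 0$.

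By Lemma \ref{lem:theta} it remains to treat $\theta=\theta_M$ with $h^0(f^*M)=0$. Take $N=f^*M$ above. The functions $\log\theta_M(z)$ and $\log\vartheta(e+z)$ differ by a polynomial of degree at most two. With \eqref{eq:grad} this gives
$$(\Psi_x\theta_M)(0)=\theta_M(0)\,(\Psi_x\log\vartheta)(e).$$
By its uniqueness, $S$ is $\sigma$-invariant. In trivializations pulled back from $C$ we can thus write $S(\sigma^i\tilde x,\sigma^j\tilde x)=S_{j-i}$ for $i\neq j$. Lemma \ref{lem:fay} gives, for distinct $i,j,k$,
$$\partial_i\partial_j\partial_k\log\vartheta(e)=S_{j-i}S_{k-j}S_{i-k}+S_{k-i}S_{j-k}S_{i-j}.$$
This is an even function of $(i,j,k)$. As $F$ is odd, $(\Psi_x\log\vartheta)(e)=0$.
\end{proof}

\section{Reconstructing the cover}\label{sec:rec}

Throughout this section $n\geqslant6$ and $\Cliff(C)\geqslant19$. Hence $\gon(C)\geqslant21$ and $g\geqslant39$. Let $f'\colon\tC'\to C'$ be a second cover of degree $n$ with the same triple $(P,\Xi,\sigma)$. Then $C'$ has genus $g$, and both covers give the same $\mathcal L$.

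For $\gamma=\eta^a$ write $\gamma'=\eta'^{\,a}$. If $\gamma\neq\OO$, then $V_\gamma$ and $H^0(K_{C'}\gamma')$ are the same eigenspace of $T_0^*P$. We denote this identification by
$$V_\gamma\longrightarrow H^0(K_{C'}\gamma'),\qquad \ell\longmapsto\ell'.$$

\subsection{Triple points of theta divisors}
Fix distinct non-trivial $\alpha,\beta\in G$ with $\beta\notin C-C$. For $M\in\Pic^{g-1}(C)$ put $M_0=M$, $M_1=M\beta$ and $M_2=M\alpha$. When $h^0(M_i)=1$, let $s_i$ and $t_i$ generate $H^0(M_i)$ and $H^0(KM_i^{-1})$. Put $\ell_{ij}=s_it_j$, so that
$$\ell_{01}\in V_{\beta^{-1}},\quad \ell_{10}\in V_\beta,\quad\ell_{02}\in V_{\alpha^{-1}},\quad\ell_{21}\in V_{\alpha\beta^{-1}}.$$

\begin{definition}
We call $M$ \emph{good} if $h^0(M\gamma)=1$ for $\gamma\in\{\OO,\alpha,\beta\}$ and $h^0(M\gamma)=0$ for all other $\gamma\in G$.
\end{definition}

On $C$, every zero of $\ell_{01}$ is a zero of $\ell_{02}\ell_{21}$. We will transfer this property to $C'$. For $x'\in C'$ let $\Lambda\subset|K\beta^{-1}|$ consist of the divisors of the sections $\omega$ with $\omega'(x')=0$, and put
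$$Z=\{(D,E)\in C^{(g-1)}\times C^{(g-1)}: D+E\in\Lambda\}.$$

\begin{lem}\label{lem:span}
For general $x'\in C'$, every irreducible component of $Z$ contains a point at which $M=\OO(D)$ satisfies $h^0(M_0)=h^0(M_1)=1$ and $\ell'_{10}(x')\neq0$.
\end{lem}
\begin{proof}
The moving part of $\Lambda$ maps $C$ birationally onto a curve in $\PP^{g-3}$. Otherwise it would have degree two onto a curve of degree at most $g-1$, and projection from $g-4$ points would give $\gon(C)\leqslant6$.

The system $|K\beta^{-1}|$ is therefore birational too, and it has no base points because $\beta\notin C-C$. Since $\Lambda$ moves with $x'$, it either has no base point, or its base divisor is a single general point $x$. The map $Z\to\Lambda$ is finite and flat, so all components of $Z$ dominate $\Lambda$. By (F3), $Z$ is irreducible in the first case. In the second case its components are $\{x\in D\}$ and $\{x\in E\}$.

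By (F3) again, the pairs $B\leqslant H$ with $\deg B=g-2$ and $H\in|K\beta^{-1}|$ form an irreducible variety. It is finite over $|K\beta^{-1}|$ and surjects onto $C^{(g-2)}$. Hence a general $H$ is reduced, and each $B\leqslant H$ of degree $g-2$ has the following generic properties: $h^0(\beta(B))=0$, and $|K(-B)|$ is a base-point-free pencil. As $x'$ is general, $\Lambda$ contains such an $H$. Given a component of $Z$, we can choose $B\leqslant H$ so that $(B+p,H-B-p)$ lies in it for at least $g-1$ of the $g$ points $p\in H-B$.

For $M=\OO(B+p)$ we have $h^0(M_0)=h^0(M_1)=1$. Put $\nu_p=s_1t_1$ and $\tau_p=s_0t_0$, so that $\nu_p\tau_p=\ell_{01}\ell_{10}$ and $\dv\ell_{01}=H$. No non-zero canonical form vanishes on $H-B$, because $h^0(\beta(B))=0$. So $\nu_p$ vanishes on $H-B-p$ but not at $p$, and the $\nu_p$ are a basis of $H^0(K)$.

Let $\tau,\bar\tau$ be a basis of $H^0(K(-B))$. By the base-point-free pencil trick, the kernel of $H^0(K)\otimes H^0(K(-B))\to H^0(K^2)$ is spanned by $\tau\otimes\bar\tau-\bar\tau\otimes\tau$. If $\sum c_p\nu_p\otimes\tau_p$ equals this tensor, evaluating the first factor at $p$ shows that $c_p\neq0$ for all $p$. Thus any $g-1$ of the products $\nu_p\tau_p$ are independent. The corresponding sections $\ell_{10}$ form a basis of $V_\beta$, so the $\ell_{10}'$ do not all vanish at $x'$.
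\end{proof}

\begin{prop}\label{prop:zeros}
For general $x'\in C'$, every good $M$ with $\ell'_{01}(x')=0$ satisfies $\ell'_{02}(x')\,\ell'_{21}(x')=0$.
\end{prop}
\begin{proof}
Let $M^\circ$ be good with $\ell'_{01}(x')=0$. By (F1), for $(M,z)$ near $(M^\circ,0)$ the cohomology of $f^*M\otimes z$ is computed by a $3\times3$ matrix $\mathcal A(M,z)$, and $\theta_M(z)$ is a unit times $\det\mathcal A(M,z)$. Since $f_*f^*M=\bigoplus M\gamma$, we may assume that
$$\mathcal A(M,0)=\diag(\delta_0,\delta_1,\delta_2),$$
where $\delta_i(M)$ is a local equation of $\{h^0(M_i)>0\}$. Let $\lambda_{ij}$ and $q_{ij}$ be the linear and quadratic parts in $z$ of the entries. When $\delta_i=\delta_j=0$, the form $\lambda_{ij}$ is the restriction of $\ell_{ij}$ to $T_0P$, up to a non-zero scalar. For $i=j$ this restriction is zero.

Now let $(D,E)\in Z$ vary near the point $(\dv s_0,\dv t_1)$ defined by $M^\circ$, and put $M=\OO(D)$. Then $\delta_0=\delta_1=0$ and $\lambda_{00}=\lambda_{11}=0$. The expansion of $\det\mathcal A$ begins with the quadratic term $-\delta_2\lambda_{01}\lambda_{10}$. Modulo $\lambda_{01}$, the cubic term of $\theta_M$ is therefore a non-zero multiple of that of $\det\mathcal A$, which is
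$$\lambda_{10}\,Q_M,\qquad Q_M=\lambda_{02}\lambda_{21}-\delta_2q_{01}.$$

Write $(\beta,\alpha^{-1},\alpha\beta^{-1})=(\eta^a,\eta^b,\eta^c)$. Apply Proposition \ref{prop:cubic} to the cover $f'$, the point $x'$ and the section $\theta_M$. All the vectors $u_m$ attached to $x'$ annihilate $\lambda_{01}$, by the definition of $Z$. So $\Psi_{x'}$ kills the multiples of $\lambda_{01}$, and we obtain
$$\ell'_{10}(x')\cdot\Phi(Q_M)=0,\qquad \Phi=\sum\kappa(a,a_2,a_3)\,u_{a_2}u_{a_3}.$$
By Lemma \ref{lem:span}, $\ell'_{10}(x')\neq0$ on a dense subset of $Z$. By continuity, $\Phi(Q_{M^\circ})=0$. But $Q_{M^\circ}$ is a non-zero multiple of $\ell_{02}\ell_{21}$, and
$$\Phi(\ell_{02}\ell_{21})=2\kappa(a,b,c)\,\ell'_{02}(x')\,\ell'_{21}(x').$$
Since $\kappa(a,b,c)\neq 0$, the proposition follows.
\end{proof}

\subsection{An auxiliary divisor}\label{sub:aux}
We now construct a divisor $B$ of degree $g-3$ that gives many good line bundles of the form $\OO(B+p+q)$. This step concerns $C$ alone.

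Call a divisor \emph{short} if it is a difference of two effective divisors of the same degree $k\leqslant10$. Since $\gon(C)>20$, a line bundle is represented by at most one short divisor. Let $\Sigma\subset C$ be the finite set of points occurring in short divisors whose class is $n$-torsion.

For $\gamma\in\Pic^0(C)$ let $\|\gamma\|$ be the least $k$ such that $\gamma$ is a difference of two effective divisors of degree $k$. The difference map is surjective for $2k\geqslant g$, so $\|\gamma\|\leqslant\lceil g/2\rceil$. If $\|\gamma\|\leqslant5$, then $\|\gamma^2\|=2\|\gamma\|$ by the uniqueness of short divisors. So the maximum of $\|\cdot\|$ on $G$ is at least $6$.

From now on, fix $\alpha\in G$ such that $d=\|\alpha\|$ is minimal subject to $d\geqslant6$. Call $\beta\in G$ \emph{admissible} if neither $\beta$ nor $\alpha\beta^{-1}$ lies in $C-C$.

\begin{prop}\label{prop:aux}
There is an effective divisor $B$ of degree $g-3$ with the following properties.
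\begin{enumerate}[(i)]
\item One has $h^0(\gamma(B))=1$ for $\gamma\in\{\OO,\alpha\}$ and $h^0(\gamma(B))=0$ for all other $\gamma\in G$. For $\bar B\in|\alpha(B)|$, one has $H^0(K(-B))\cap H^0(K(-\bar B))=0$.
\item For admissible $\beta$, the base divisor of the pencil $|K\beta^{-1}(-B)|$ has degree at most $7$ and is disjoint from $\Sigma$.
\item The map defined by such a pencil is not a composition of two maps of degree at least two. The net $|K\alpha^{-1}(-B)|$ defines a birational map onto a plane curve.
\end{enumerate}
\end{prop}

The proof needs three lemmas. The first is a dimension count of the kind used for Martens' theorem.

\begin{lem}\label{lem:base}
Let $(m,j)$ be $(0,10)$ or $(1,6)$. Let $\mathcal N\subset\Pic^{g+m}(C)$ be irreducible and locally closed of codimension at most $j$. Suppose that for each $N\in\mathcal N$ there is an effective divisor $R$ of degree $b$ with $h^0(N(-R))\geqslant2$. Then $b\leqslant 2m+j-1$.
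\end{lem}
\begin{proof}
After shrinking $\mathcal N$ and increasing $b$, we may assume that $L=N(-R)$ is the pullback of $\OO(1)$ under a map $C\to\PP^1$. These $L$ depend on at least $g-j-b$ parameters, so the maps depend on at least three more. The tangent space to the space of maps is $H^0(L^2)$. Hence $h^0(L^2)\geqslant g-j-b+3$ for some $L$.

If $h^1(L^2)\geqslant2$, then $\Cliff(C)\leqslant2(m+j-2)\leqslant16$, which is false. So Riemann--Roch gives $h^0(L^2)\leqslant g+2m-2b+2$, and the bound follows.
\end{proof}

Write $\alpha=\OO(\bar B_0-B_0)$ with $B_0,\bar B_0$ effective and disjoint of degree $d$. We claim that
\begin{equation}\label{eq:start}
h^0(\gamma(B_0))\leqslant1\ \text{ for all }\gamma\in G,\qquad h^0(K(-B_0-\bar B_0))\leqslant g-d-6.
\end{equation}
If $|\gamma(B_0)|$ moved, it would have a member meeting $B_0$ and a member meeting $\bar B_0$. Then $\|\gamma\|$ and $\|\gamma\alpha^{-1}\|$ would be less than $d$, hence at most $5$. This gives $d\leqslant10<\gon(C)$, a contradiction. For the second inequality put $r=\dim|B_0+\bar B_0|$, so that its left side is $g-2d+r$. The inequality is clear if $r=0$ or if the left side is at most $1$. Otherwise it follows from $2d-2r\geqslant\Cliff(C)$.

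For $c\in\{3,4,5\}$ let $\mathcal U_c$ be the set of $B\in C^{(g-c)}$ such that
\begin{itemize}
\item $h^0(\gamma(B))\leqslant1$ for all $\gamma\in G$, and $|\alpha(B)|$ has a member $\bar B$;
\item the spaces $U=H^0(K(-B))$ and $\bar U=H^0(K(-\bar B))$ meet in zero.
\end{itemize}
We identify $\mathcal U_c$ with an open subset of $W_{g-c}\cap\alpha^{-1}W_{g-c}$. By (F2), it is smooth of codimension $2c$ in $\Pic^{g-c}(C)$, with conormal space $U\oplus\bar U$.

By \eqref{eq:start}, $\mathcal U_5$ contains $B_0+F$ for a general effective divisor $F$ of degree $g-5-d$. Let $\XX_5$ be the component containing these points. For $c=4,3$, let $\XX_c$ be the component of $\mathcal U_c$ containing $B+y$ for general $(B,y)\in\XX_{c+1}\times C$.

\begin{lem}\label{lem:move}
Let $p\in C$. A general $B\in\XX_c$ satisfies $p\notin B$, $p\notin\bar B$ and $h^0(K(-B-\bar B_0))=0$.
\end{lem}
\begin{proof}
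These conditions are open and are preserved by adding a general point, so we may take $c=5$. The last one holds at $B_0+F$ by \eqref{eq:start}.

If every $B\in\XX_5$ contains $p$, then $p\in B_0$ and $\XX_5\subset p+W_{g-6}$. Comparing conormal spaces at $B=B_0+F$ gives
$$U\subsetneq H^0(K(-B+p))\subset U\oplus\bar U.$$
So the middle space meets $\bar U$ non-trivially. But the intersection is $H^0(K(-B_0-\bar B_0+p-F))$, which is zero by \eqref{eq:start}. The argument for $\bar B$ is symmetric.
\end{proof}

\begin{lem}\label{lem:key}
Let $c\in\{3,4\}$, $\gamma\in G$ and $p\in C$. Suppose that $\gamma(B+p)$ is effective for all $B\in\XX_c$, and that $h^0(\gamma(B+p))=1$ for general $B\in\XX_{c+1}$. Then $\gamma(p)$ or $\gamma\alpha^{-1}(p)$ is effective.
\end{lem}
\begin{proof}
Let $B\in\XX_{c+1}$ be general, let $D\in|\gamma(B+p)|$, and put $T=H^0(K(-D))$. Then $\dim T=c$. Let $R_0$ be the base divisor of $|K(-D)|$. Subtracting $c-2$ fixed points from $K(-D)$ gives a family of codimension $2c+2\leqslant10$ in $\Pic^g(C)$. So $\deg R_0\leqslant9$ by Lemma \ref{lem:base}.

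By hypothesis $\XX_c$ lies in a translate of $W_{g-c+1}$. Comparing conormal spaces at $B+y$, for general $y$, gives
$$T(-y)\subset U(-y)\oplus\bar U(-y),$$
where $(-y)$ denotes the subspace of forms vanishing at $y$. The spaces $T(-y)$ span $T$, so $T\subset U\oplus\bar U$. Moreover, the projection $T\to U$ preserves vanishing at a general point. It is therefore multiplication by a rational function $h$, and the projection to $\bar U$ is multiplication by $1-h$. Consequently
\begin{align*}
D+R_0+\dv(h)&=B+R&&\text{if }h\neq0,\\
D+R_0+\dv(1-h)&=\bar B+\bar R&&\text{if }h\neq1,
\end{align*}
with $R,\bar R$ effective of degree $\deg R_0+1\leqslant10$.

If $h\neq0,1$, then $R-\bar R$ is a short divisor representing $\alpha$. Hence $d\leqslant10$ and $R-\bar R=\bar B_0-B_0$. So $R\geqslant\bar B_0$, and the forms in $hT$ vanish on $B+\bar B_0$. This contradicts Lemma \ref{lem:move}.

If $h=1$, then $\Delta=D-B-p=R-R_0-p$ is the short divisor representing $\gamma$, so it does not depend on $B$. By Lemma \ref{lem:move}, the general divisor $B$ is disjoint from $\Delta+p$. Since $B+\Delta+p\geqslant0$, we get $\Delta+p\geqslant0$, and $\gamma(p)$ is effective. If $h=0$, the same argument with $\bar B$ shows that $\gamma\alpha^{-1}(p)$ is effective.
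\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
We show that a very general $B\in\XX_3$ works.

(i) Let $\gamma\in G\setminus\{\OO,\alpha\}$, and suppose that $\gamma(B)$ is effective for all $B\in\XX_4$. Then $h^0(\gamma(B+p))=1$ for general $(B,p)\in\XX_5\times C$. By Lemma \ref{lem:key} with $c=4$, one of $\gamma(p)$ and $\gamma\alpha^{-1}(p)$ is effective for general $p$. This is impossible, as $\gamma$ and $\gamma\alpha^{-1}$ are non-trivial. So $h^0(\gamma(B))=0$ generically on $\XX_4$, and hence on $\XX_3$. The other assertions hold on all of $\mathcal U_3$.

(ii) Lemma \ref{lem:base} with $(m,j)=(1,6)$ bounds the degree of the base divisor of $|K\gamma^{-1}(-B)|$ by $7$, for every $\gamma\in G$. Suppose that $p\in\Sigma$ is a base point of $|K\beta^{-1}(-B)|$ for general $B\in\XX_3$. Then $\beta(B+p)$ is effective on all of $\XX_3$, and hence also on $\XX_4$. By the proof of (i), $h^0(\beta(B+p))=1$ for general $B\in\XX_4$. Lemma \ref{lem:key} with $c=3$ shows that $\beta$ is not admissible.

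(iii) Let $|N|$ be one of these systems, with base divisor $R$ of degree $b\leqslant7$. If the assertion fails, then its map factors through some $\pi\colon C\to C_1$ of degree at least two. If $C_1$ has positive genus, then $N=\OO(\pi^*D+R)$, and there are only countably many such $\pi$ up to isomorphism. If $C_1=\PP^1$, then $N=\OO(kD+R)$ with $k\geqslant2$ and $D$ a fibre of $\pi$. In both cases $D$ is effective of degree at most $(g+1-b)/2$. So $N$ lies in a countable union of families of dimension at most $(g+8)/2$. This is less than $\dim\XX_3=g-6$.
\end{proof}

\subsection{Finding the curve}
Fix $B$ as in Proposition \ref{prop:aux}. The three-dimensional space $H^0(K\alpha^{-1}(-B))\subset V_{\alpha^{-1}}$ defines non-constant maps
$$\varphi\colon C\to\PP^2,\qquad\varphi'\colon C'\to\PP^2$$
to the same plane, and $\varphi$ is birational onto its image.

Let $\beta$ be admissible. Let $\psi\colon C\to\PP^1$ be the map defined by $|K\beta^{-1}(-B)|$, and let $R$ be the base divisor of this pencil. For every non-trivial $n$-torsion line bundle $\gamma$ on $C$ and every $y\in C$ we have
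\begin{equation}\label{eq:R}
h^0(\gamma(R))=0,\qquad\text{and}\qquad h^0(\gamma(R+y))=0\ \text{ if }\gamma\notin C-C.
\end{equation}
Indeed, a section would give a short divisor representing $\gamma$. Its negative part is supported on $\Sigma$, hence is disjoint from $R$, and so is zero in the first case and at most $y$ in the second.

Let $x'\in C'$ be general. Up to a scalar there is a unique non-zero $\omega\in H^0(K\beta^{-1}(-B))$ with $\omega'(x')=0$. It moves with $x'$, so
$$\dv\omega=B+R+A,$$
where $A$ is a general fibre of $\psi$. In particular $A$ is reduced, and it avoids $B$ and the base points of all the systems $|K\gamma^{-1}(-B)|$ with $\gamma\in G$.

\begin{lem}\label{lem:fibre}
The map $\varphi$ is injective on $A$, and $\varphi(A)$ is not contained in a line. For distinct $p,q\in A$, the line bundle $\OO(B+p+q)$ is good.
\end{lem}
\begin{proof}
Let $\gamma\in G\setminus\{\beta\}$, and let $\varphi_\gamma$ be the map defined by $|K\gamma^{-1}(-B)|$. No member of this system contains $A$, because $K\gamma^{-1}(-B-A)\cong\beta\gamma^{-1}(R)$ has no sections by \eqref{eq:R}. So $\varphi_\gamma$ does not factor through $\psi$. By Proposition \ref{prop:aux}(iii), $(\psi,\varphi_\gamma)$ is birational onto its image, and $\varphi_\gamma$ is injective on $A$. The case $\gamma=\alpha$ gives the first two claims.

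For every $\gamma\neq\beta$, the points $p,q$ thus impose independent conditions on $|K\gamma^{-1}(-B)|$, so $h^0(\gamma(B+p+q))=h^0(\gamma(B))$. For $\gamma=\beta$ they impose exactly one condition, so $h^0(\beta(B+p+q))=1$.
\end{proof}

The next proposition is obtained by differentiating Proposition \ref{prop:zeros} at all these good line bundles and adding the results.

\begin{prop}\label{prop:deform}
Let $A_0=\{p\in A:\varphi(p)=\varphi'(x')\}$. If $\xi\in V_{\alpha\beta^{-1}}$ vanishes on $R$ and on $A_0$, then $\xi'(x')=0$.
\end{prop}
\begin{proof}
Put $V=V_{\alpha\beta^{-1}}$ and $V^0=\{\xi\in V:\xi'(x')=0\}$. Let $B_t$ run through a small neighbourhood of $B$ in $C^{(g-3)}$. The section $\omega$ extends to a holomorphic family $\omega_t\in H^0(K\beta^{-1}(-B_t))$ with $\omega_t'(x')=0$. Write
$$\dv\omega_t=B_t+E_t,\qquad E_t=R_t+\sum_{p\in A}p_t .$$
Restriction to $E_t$ gives linear maps
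$$\rho_t\colon V\longrightarrow H^0\bigl(K\alpha\beta^{-1}|_{R_t}\bigr)\oplus\bigoplus_{p\in A}\CC e_p,$$
where we trivialize each summand of the target. Since $K\alpha\beta^{-1}(-E_t)\cong\alpha(B_t)$ and $h^1(K\alpha\beta^{-1})=0$, these maps compute the cohomology of $\alpha(B_t)$.

Let $\rho$ be the map at $B_t=B$, and let $\dot\rho_v$ be its derivative along $v\in T_BC^{(g-3)}$. The kernel of $\rho$ is a line $\CC\ell$. We claim that
\begin{equation}\label{eq:surj}
T_BC^{(g-3)}\longrightarrow\coker\rho,\qquad v\longmapsto\dot\rho_v(\ell)
\end{equation}
is surjective. Indeed, $T_BC^{(g-3)}$ is the annihilator of $H^0(K(-B))$ in $H^1(\OO)$. By (F1), the dual of \eqref{eq:surj} is therefore the natural map
$$H^0(K(-\bar B))\longrightarrow H^0(K)/H^0(K(-B)),$$
which is injective by Proposition \ref{prop:aux}(i).

Let $p\in A\setminus A_0$. By Lemma \ref{lem:fibre} we can choose $q\in A$ such that $\varphi(p)$, $\varphi(q)$, $\varphi'(x')$ are not collinear. The section $\ell_{02}$ of the good line bundle $\OO(B+p+q)$ defines the line through $\varphi(p)$ and $\varphi(q)$, so $\ell'_{02}(x')\neq0$.

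Let $\rho^{pq}_t$ be the square matrix obtained from $\rho_t$ by omitting the coordinates $e_p$ and $e_q$. It computes the cohomology of $\alpha(B_t+p_t+q_t)$, and at $B$ its kernel is $\CC\ell$. By the surjectivity of \eqref{eq:surj}, its determinant defines a smooth hypersurface $Y$ through $B$. Along $Y$ the kernel has a holomorphic generator $\ell_t$ extending $\ell$.

For $B_t\in Y$, the line bundle $\OO(B_t+p_t+q_t)$ is good by semicontinuity. Up to scalars it has $\ell_{01}=\omega_t$ and $\ell_{21}=\ell_t$, and still $\ell'_{02}(x')\neq0$. Proposition \ref{prop:zeros} gives $\ell_t\in V^0$. In particular $\ell\in V^0$. We deduce that for $v\in T_BC^{(g-3)}$ and $\xi_p\in V$,
\begin{equation}\label{eq:first}
\dot\rho_v(\ell)+\rho(\xi_p)\in\CC e_p\quad\Longrightarrow\quad\xi_p\in V^0.
\end{equation}
Indeed, the hypothesis gives $\dot\rho_v^{pq}(\ell)+\rho^{pq}(\xi_p)=0$. So $v$ is tangent to $Y$, and $\xi_p$ differs from the derivative of $\ell_t$ along $v$ by a multiple of $\ell$.

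Finally, let $\xi$ be as in the statement, so that $\rho(\xi)=\sum_{p\in A\setminus A_0}r_pe_p$. Fix a linear right inverse of \eqref{eq:surj}, and let $v_p$ be the image under it of the class of $r_pe_p$. These classes add up to zero in $\coker\rho$, so $\sum v_p=0$. Choose $\xi_p\in V$ with
$$\dot\rho_{v_p}(\ell)+\rho(\xi_p)=r_pe_p.$$
By \eqref{eq:first}, each $\xi_p$ lies in $V^0$. Summing over $p$ gives $\rho(\sum\xi_p)=\rho(\xi)$. Hence $\xi\in\sum\xi_p+\CC\ell\subset V^0$.
\end{proof}

\begin{lem}\label{lem:count}
More than half of the elements of $G$ are admissible.
\end{lem}
\begin{proof}
Let $s$ be the cardinality of $G\cap(C-C)$. At most $2s$ elements are not admissible, so it suffices to show that $n>4s$. This is clear if $s=1$. By the uniqueness of short divisors, the powers $\gamma^k$ with $\OO\neq\gamma\in G\cap(C-C)$ and $1\leqslant k\leqslant10$ are distinct and non-trivial. So $n\geqslant10(s-1)+1$, which exceeds $4s$ for $s\geqslant2$.
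\end{proof}

\begin{prop}\label{prop:curve}
There is an isomorphism $\iota\colon C'\to C$ with $\varphi'=\varphi\circ\iota$.
\end{prop}
\begin{proof}
Choose an admissible $\beta$. If $\varphi'(C')\not\subset\varphi(C)$, then $A_0$ is empty for general $x'$. Proposition \ref{prop:deform} then gives $\xi'=0$ for all $\xi\in H^0(K\alpha\beta^{-1}(-R))$. This is absurd, since this space is non-zero and $\xi\mapsto\xi'$ is injective.

As $\varphi$ is birational onto its image, we obtain a non-constant map $\iota$ with $\varphi'=\varphi\circ\iota$. It is an isomorphism because both curves have genus $g\geqslant2$.
\end{proof}

\subsection{Finding the line bundle}
The map $\iota$ does not depend on $\beta$. We use it to identify $C'$ with $C$.

\begin{prop}\label{prop:eta}
One has $\eta'\cong\eta$.
\end{prop}
\begin{proof}
Let $\beta$ be admissible and put $\gamma=\alpha\beta^{-1}$. For general $x'\in C'=C$ we have $A_0\subset\{x'\}$. By Proposition \ref{prop:deform}, every $\xi\in H^0(K\gamma(-R))$ with $\xi(x')=0$ has $\xi'(x')=0$. So there is a non-zero rational section $\mu$ of $\gamma'\gamma^{-1}$ with $\xi'=\mu\xi$ for all $\xi\in H^0(K\gamma(-R))$.

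By the second part of \eqref{eq:R}, applied to $\gamma^{-1}$, the line bundle $K\gamma(-R)$ is globally generated. Since all the $\xi'$ are holomorphic, $\mu$ is a section of $\gamma'\gamma^{-1}(R)$. But $\gamma'\gamma^{-1}$ is $n$-torsion, so the first part of \eqref{eq:R} shows that it is trivial.

The elements $\gamma\in G$ with $\gamma'\cong\gamma$ form a subgroup. By Lemma \ref{lem:count} it contains more than half of $G$, so it is all of $G$.
\end{proof}

\section{The Torelli theorem}\label{sec:main}

\subsection{The theorem}
We can now assemble the steps.

\begin{thm}\label{thm:main}
Let $f\colon\tC\to C$ and $f'\colon\tC'\to C'$ be connected \'etale cyclic covers of degree $n\geqslant6$ of smooth complex projective curves, with $\Cliff(C)\geqslant19$. If their polarized Prym varieties are isomorphic, then there is an isomorphism $\iota\colon C'\to C$ with $\iota^*\langle\eta\rangle=\langle\eta'\rangle$. Hence the covers are isomorphic.
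\end{thm}
\begin{proof}
Identify the two polarized Prym varieties. The deck group of $f'$ acts on $(P,\Xi)$ as a group of order $n$ fixing $K(\Xi)$ pointwise. By Proposition \ref{prop:deck} it equals $\langle\sigma\rangle$, so one of its generators acts as $\sigma$. We are now in the situation of Section \ref{sec:rec}, and Propositions \ref{prop:curve} and \ref{prop:eta} give the result.
\end{proof}

\subsection{Discussion}
\begin{rem}
The two covers play different roles. The cover $f'$ supplies only the cubic relation, which holds for every curve. All the general position arguments take place on $C$. This is why no hypothesis on $C'$ is needed.
\end{rem}

\begin{rem}
The constant $19$ is needed only for the uniqueness of short divisors in Section \ref{sub:aux}. There is no reason to expect it to be optimal.
\end{rem}

\section{Examples}\label{sec:ex}

\begin{example}(Degree six)
For $n=6$, the triples of non-zero residues with sum zero are $(1,1,4)$, $(1,2,3)$, $(2,2,2)$ and their negatives. The operator of Proposition \ref{prop:cubic} is odd and contains no monomial $\partial_i^2\partial_k$. These conditions determine it up to a scalar:
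$$\Psi_x=(u_1^2u_4-2u_1u_2u_3+u_2^3)-(u_5^2u_2-2u_5u_4u_3+u_4^3).$$
\end{example}

\begin{example}(Plane curves)
A smooth plane curve of degree $m\geqslant23$ has Clifford index $m-4\geqslant19$. Theorem \ref{thm:main} therefore applies to all its \'etale cyclic covers of degree at least $6$.

For instance, let $C$ be the Fermat curve of degree $m$, and let $p,q$ be distinct points of $C$ on a coordinate line. Both $mp$ and $mq$ are line sections and $\gon(C)=m-1$, so $\eta=\OO(q-p)$ has order $m$. This cover is far from general, since $|K\eta|$ has a base point. It is nevertheless determined by its Prym variety.
\end{example}

\section{Lower degree and lower Clifford index}\label{sec:low}

For $n=3,4,5$, every three-element subset of $\ZZ/n$ is a translate of its negative. The function $F$ in the proof of Proposition \ref{prop:cubic} then vanishes on all triples of distinct elements, and the relation is empty. These degrees need another idea.

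For $n\geqslant6$ the cubic relation holds on every curve, but the reconstruction of Section \ref{sec:rec} does not always apply. For example, suppose that $C$ is a double cover of an elliptic curve and that $\eta$ is pulled back from it. Then all the maps defined by the spaces $V_\gamma$ factor through the elliptic curve, and no divisor as in Proposition \ref{prop:aux} exists. Whether $\mathcal P_g[n]$ is injective on all covers of curves of small Clifford index, for $n\geqslant6$ and $g$ large, remains open.

\end{document}
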